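# The degree of representation growth of semisimple $p$-adic groups and of $\mathrm{SL}_d(\mathbb Z)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact open subgroup of a semisimple $p$-adic group has representation growth of degree at most $1$. This is optimal, and equality holds exactly when there is a factor of type $A_1$. For $\mathrm{SL}_d(\mathbb Z_p)$ and $\mathrm{SL}_d(\mathbb Z)$ we show that the degree lies between $1/4$ and $2/7+O(1/d)$. For $\mathrm{SL}_5(\mathbb Z_p)$ it equals $2/5$.

## 1. Introduction

For a group $U$ let $\zeta_U(s)=\sum_\chi\chi(1)^{-s}$, summed over the irreducible finite-dimensional complex characters (continuous ones if $U$ is profinite). The abscissa of convergence $\alpha(U)$ is the degree of polynomial growth of the number of irreducible representations of dimension at most $n$. It is a commensurability invariant.

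Let $F$ be a finite extension of $\mathbb Q_p$, let $G$ be a semisimple $F$-group, and let $U\subset G(F)$ be a compact open subgroup. The best previous results are as follows.

- **Lower bounds.** For absolutely almost simple $G$ with Coxeter number $h$, Larsen and Lubotzky [LL] proved $\alpha(U)\ge 2/h$. They also proved $\alpha(U)\geq 1/15$ when $G$ is isotropic. For $\mathrm{SL}_d$ with $d$ large their method gives about $2/11$.
- **Upper bounds.** Aizenbud and Avni [AA] proved the first uniform bound, with exponent $745$ ($22$ for $\mathrm{SL}_d$). They noted that it is unknown whether $\alpha(\mathrm{SL}_d(\mathbb Z_p))$ has a limit. Budur [Bu] proved $\alpha(U)<2$ for $\mathrm{SL}_d$, and $\alpha(\mathrm{SL}_d(\mathbb Z))\le2$ for $d\ge3$. Herbig, Schwarz and Seaton [HSS] proved $\alpha(U)<2$ for all $G$.
- **Exact values.** $\alpha(\mathrm{SL}_d(\mathbb Z_p))=2/d$ is known for $d=2$ [Ja], $d=3$ [AKOV1] and $d=4$ [Zo].

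These upper bounds come from rational singularities of representation varieties of surface groups. That method tests convergence only at even integers, so it stops at $2$. We use a different method.

**Theorem A.** For every semisimple $G$ one has $\alpha(U)\le 1$. Equality holds if and only if $\mathrm{Lie}(G)\otimes\overline F$ has a factor $\mathfrak{sl}_2$.

**Theorem B.** Let $G$ be absolutely almost simple of type $A_{d-1}$.

1. If $d\le5$, then $\alpha(U)=2/d$.
2. If $d\ge6$, then $\alpha(U)\le \frac27+\frac1d$.
3. If $G=\mathrm{SL}_d$, then $\alpha(U)\ge \lfloor d^2/4\rfloor/(d^2-1)\ge\frac14$.

**Theorem C.** For $d\ge6$ one has $\frac14\le\alpha(\mathrm{SL}_d(\mathbb Z))\le\frac27+\frac8d$.

Theorem A gives the optimal universal exponent in the problem solved qualitatively in [AA]. Theorems B and C place all limit points, as $d\to\infty$, in the interval $[1/4,\,2/7]$. By [AKOV2], Theorem C extends to all arithmetic groups of type $A_{d-1}$ over number fields that have the congruence subgroup property.

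I do not prove that the limit exists. I expect that it does and that it equals $1/4$.

**Method.** The orbit method turns $\zeta_U$ into a height integral on the Lie algebra, of the kind studied in [CT]. Its convergence is decided by one extremal valuation. We perturb that valuation, and extremality gives an inequality over the residue field.

For Theorem A the perturbation is a scaling. For Theorem B we also move the lattice, in a direction determined by a generic element of a Lagrangian subalgebra of a loop algebra. Such subalgebras go back to Stolin's work [St] on the Yang–Baxter equation. The depth filtrations are those of Moy and Prasad, and the use of root valuations follows [GKM].

## 2. Extremal valuations

Let $O$ be a valuation ring with fraction field $K$ and valuation $v$. For lattices $M$ and $M'=gM$ in a $K$-vector space put $[M:M']=v(\det g)$. For a linear map $f$ of $K^n$ put
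$$\deg f=[O^n:O^n\cap f^{-1}O^n].$$
This is the maximum of $-v(\Delta)$ over all minors $\Delta$ of $f$, including the empty minor. For $x$ in a Lie algebra $\mathfrak g$ with a fixed basis put $w(x)=\deg(\operatorname{ad}x)$.

By the orbit method [Ho], [Ja], the irreducible characters of a suitable open subgroup of $U$ correspond to coadjoint orbits $\Omega$ and have degree $|\Omega|^{1/2}$. Identify $\mathfrak g=\mathrm{Lie}(G)$ with its dual. The orbit of $x\in\mathfrak g(F)$ has size $q^{w(x)}$ up to bounded factors, where $q$ is the size of the residue field. Hence $\alpha(U)$ is the abscissa of convergence of
$$\int_{\mathfrak g(F)}q^{-(1+s/2)\,w(x)}\,dx.\tag{2.1}$$

### Valued fields

Fix a field $k$ of characteristic $0$. Let $\mathfrak g$ be a semisimple Lie algebra over $k$, or $\mathfrak{gl}_d$. It has dimension $N$ and carries the Killing form or the trace form $\langle\,,\rangle$.

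A *valued field* will mean the algebraic closure $K$ of a discretely valued field containing $k$, with a valuation $v:K^\times\to\mathbb Q$ that is trivial on $k$. Write $O$ for the valuation ring and $\Bbbk$ for the residue field. A $k$-derivation $\partial$ of $K$ is *logarithmic* if $v(\partial f)\ge v(f)$ for all $f$.

We enlarge $K$ in two ways, always passing to an algebraic closure afterwards:

- by adjoining variables $t_j$ with the Gauss valuation;
- by adjoining a variable $\tau$ with the monomial valuation $v(\tau)=\eta\in\mathbb Q_{>0}$.

A logarithmic derivation extends to a logarithmic derivation that kills the new variables, and each $\partial/\partial t_j$ is logarithmic. This is clear on the rational function field. It passes to algebraic extensions because these are tame in residue characteristic $0$.

Let $A=\mathfrak g\otimes O$, a self-dual lattice. For $x\in\mathfrak g(K)$ put
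$$Z=\{z\in A:[x,z]\in A\}.$$
Its dual lattice is $Z^\vee=A+[x,A]$, and $w(x)=[A:Z]=[Z^\vee:A]$. A *tangent lattice* at $x$ is a lattice
$$\Lambda=Z^\vee+O\,\partial_1x+\dots+O\,\partial_nx$$
with all $\partial_i$ logarithmic. Put
$$\mu(x)=\sup_\Lambda\,[\Lambda:Z^\vee].$$
This measures the number of moduli of the orbit of $x$ modulo $A$. For $\mathfrak{gl}_d$, the functions $\mu$, $w$ and $\deg$ are invariant under translation by $A$ and under conjugation by $\mathrm{GL}_d(O)$.

**Lemma 2.1.** Every tangent lattice satisfies $[Z,Z]\subset\Lambda^\vee$.

*Proof.* For $z,z'\in Z$ we have $\langle x,[z,z']\rangle\in O$. Apply a logarithmic derivation $\partial$. The terms $\langle x,[\partial z,z']\rangle$ and $\langle x,[z,\partial z']\rangle$ are integral, since $\partial z$, $\partial z'$, $[x,z]$ and $[x,z']$ lie in $A$. Hence $\langle\partial x,[z,z']\rangle\in O$. Also $[Z,Z]\subset Z$. ∎

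**Proposition 2.2.** Put $H=w$ if $\mathfrak g$ is semisimple, and $H=\deg$ if $\mathfrak g=\mathfrak{gl}_d$. There is a constant $c=c(\mathfrak g)\ge0$ with the following properties.

1. $\mu(x)\le cH(x)$ for all valued fields $K$ and all $x\in\mathfrak g(K)$.
2. There is an *extremal* pair $(x,\Lambda)$, meaning that $H(x)>0$ and $[\Lambda:Z^\vee]=cH(x)$.
3. If $k=F$ and $\mathfrak g=\mathrm{Lie}(G)$, then $\alpha(U)\le2c$.

*Proof.* Choose a smooth projective variety $X\supset\mathfrak g$ with simple normal crossings boundary $\bigcup D_i$. Choose it so that the graph of $\operatorname{ad}x$, and for $\mathfrak{gl}_d$ also the graph of $x$, extend to morphisms from $X$ to Grassmannians.

Let $n_i(x)$ be the valuation at $x$ of a local equation $u_i$ of $D_i$. Then $w=\sum w_in_i$ and $H=\sum H_in_i$ for integers $w_i\ge0$ and $H_i>0$. Let $a_i+1$ be the order of the pole of the volume form $dx$ along $D_i$, and put
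$$c=\max_i\frac{a_i-w_i}{H_i}.$$

Locally on $X$, the form $dx$ is a unit times $\prod u_i^{-a_i}$ times a wedge of forms $du_i/u_i$ and $du_l$, where the $u_l$ are further regular coordinates. So any $N$ logarithmic derivations satisfy
$$-v\det(\partial_1x,\dots,\partial_Nx)\le\sum a_in_i(x).\tag{2.2}$$

Let $\Lambda$ be a tangent lattice at $x$. Put $x'=hx+\xi$, where $h=\prod\exp(t_j\operatorname{ad}Y_j)$ for a basis $Y_j$ of $[\mathfrak g,\mathfrak g]\otimes\overline k$ consisting of nilpotent elements. Take the $t_j$ and the coordinates of $\xi$ to be new Gauss variables. The logarithmic derivatives of $x'$ span a module containing $h\Lambda$. Since $w(x')=w(x)$ and $H(x')=H(x)$, inequality (2.2) for $x'$ gives $[\Lambda:A]\le w(x)+cH(x)$. This proves (1).

For (2), take $i$ attaining the maximum. Let $x$ be the generic point of $\mathfrak g$, with $v=\operatorname{ord}_{D_i}$. The derivations $u_i\,\partial/\partial u_i$ and $\partial/\partial u_l$ give equality in (2.2). In particular $c\geq 0$.

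For (3), the variety $X(F)$ is compact. Locally on it, (2.1) is bounded by a product of integrals $\int|u_i|^{(1+s/2)w_i-a_i}\,du_i/|u_i|$ over discs. These converge for $s>2c$. ∎

## 3. Proof of Theorem A

For a Lie algebra $\mathfrak h$ write $\operatorname{ab}\mathfrak h=\dim\mathfrak h/[\mathfrak h,\mathfrak h]$. The first lemma adapts the inductive proof of Mantel's theorem.

**Lemma 3.1.** Let $\Phi$ be a reduced root system. Suppose that $S\subset\Phi^+$ contains no solution of $\alpha+\beta=\gamma$. Then $2|S|\le|\Phi^+|+\operatorname{rk}\Phi$.

*Proof.* We may assume that $S$ is nonempty. Take $\gamma\in S$ of maximal length. The positive roots other than $\gamma$ that are not orthogonal to $\gamma$ form pairs $\{\alpha,\pm s_\gamma\alpha\}$.

If such an $\alpha$ lies in $S$, then $s_\gamma\alpha=\alpha\pm\gamma$. So one of $\gamma$, $\alpha$ and the partner of $\alpha$ is the sum of the other two, and the partner is not in $S$. Hence $2|S\setminus\gamma^\perp|\le|\Phi^+\setminus\gamma^\perp|+1$. Now apply induction to $\Phi\cap\gamma^\perp$. ∎

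**Lemma 3.2.** Let $\mathfrak g$ be simple over an algebraically closed field of characteristic $0$. Let $\mathfrak h$ be a subalgebra that centralizes some $Y\ne0$. Then $2\operatorname{ab}\mathfrak h\le N-\dim\mathfrak h$, and the inequality is strict unless $\mathfrak g=\mathfrak{sl}_2$.

*Proof.* The function $\operatorname{ab}$ is upper semicontinuous. By Borel's fixed point theorem we may therefore assume that $\mathfrak h$ is stable under a Borel subgroup and that $Y$ spans the highest root space $\mathfrak g_\theta$. Then $\mathfrak h$ is the sum of some root spaces and a subspace $\mathfrak t'\subset\ker\theta$ of the Cartan subalgebra $\mathfrak t$.

Let $\Phi_0$ be the set of roots vanishing on $\mathfrak t'$. Let $\Phi_1=\{\alpha>0:\mathfrak g_{-\alpha}\subset\mathfrak h\}$. For $\alpha\in\Phi_1$, the corresponding $\mathfrak{sl}_2$ lies in $[\mathfrak h,\mathfrak h]$. In particular $\Phi_0\cap\Phi_1=\emptyset$. Let $\mathfrak t''\subset\mathfrak t'$ be the common kernel of $\Phi_1$, and let $S$ be the set of roots of $\mathfrak h/[\mathfrak h,\mathfrak h]$.

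Then $S\subset\Phi_0^+$, the set $S$ satisfies the hypothesis of Lemma 3.1, and $\operatorname{ab}\mathfrak h\le\dim\mathfrak t''+|S|$. Thus
$$2|S|\le|\Phi_0^+|+\operatorname{rk}\Phi_0\le|\Phi_0^+|+\dim\mathfrak t/\mathfrak t'.$$

The roots with $\langle\alpha,\theta^\vee\rangle=1$ are positive and form pairs $\{\alpha,\theta-\alpha\}$. Together with $\theta$ they span $\mathfrak t^*$. So at least $\dim\mathfrak t''$ of these pairs consist of roots that do not vanish on $\mathfrak t''$. Therefore
$$2\dim\mathfrak t''\le|\Phi^+|-|\Phi_1|-|\Phi_0^+|.$$
Adding the two inequalities gives
$$2\operatorname{ab}\mathfrak h\le|\Phi^+|-|\Phi_1|+\dim\mathfrak t/\mathfrak t'\le N-\dim\mathfrak h.$$

Suppose that equality holds. Then $\mathfrak h$ contains every positive root space, so $S$ consists of simple roots and $|S|\le\operatorname{rk}\Phi_0\le|\Phi_0^+|$. Equality then forces $S=\Phi_0^+$, which contains $\theta$. So $\theta$ is simple and $\mathfrak g=\mathfrak{sl}_2$. ∎

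*Proof of Theorem A.* First let $\mathfrak g$ be simple over $k=\overline k$, and let $(x,\Lambda)$ be extremal. Let $\mathfrak h$ be the image of $Z$ in $\mathfrak g(\Bbbk)$. Since $x\notin A$, the subalgebra $\mathfrak h$ centralizes the nonzero leading term of $x$.

Adjoin $\tau$ with $\eta=v(\tau)$ small. The Smith normal form of $\operatorname{ad}x$ gives
$$w(\tau x)=w(x)-\eta(N-\dim\mathfrak h).$$
Some tangent lattice at $\tau x$ contains $\tau\Lambda+A$. By Lemma 2.1,
$$[\Lambda+\tau^{-1}A:\Lambda]=[\Lambda^\vee:\Lambda^\vee\cap\tau A]\ge\eta\dim[\mathfrak h,\mathfrak h].$$
Therefore
$$\mu(\tau x)+w(\tau x)\ge[\Lambda:A]-\eta\big(N-\dim[\mathfrak h,\mathfrak h]\big).$$
Equivalently, $\mu(\tau x)\ge cw(x)-\eta\operatorname{ab}\mathfrak h$. Comparing with $\mu(\tau x)\le cw(\tau x)$ gives
$$c\le\frac{\operatorname{ab}\mathfrak h}{N-\dim\mathfrak h}.$$
By Lemma 3.2, $c\le1/2$, with strict inequality unless $\mathfrak g=\mathfrak{sl}_2$.

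On a direct sum of Lie algebras, $w$ is additive and $\mu$ is subadditive. So $c(\mathfrak g)$ is at most the maximum of $c$ over the simple factors of $\mathfrak g\otimes\overline k$. The upper bounds now follow from Proposition 2.2(3). If there is a factor of type $A_1$, then $\alpha(U)\ge1$ by the bound $2/h$ of [LL]. ∎

## 4. The main inequality

**Theorem 4.1.** Put $C_d=1$ for $d\le5$ and $C_d=d/7+1/2$ for $d\ge6$. Then $\mu(x)\le C_d\deg x$ for all $x\in\mathfrak{gl}_d(K)$.

We need some notation. Suppose that a vector space has a basis $e_j$ with rational weights $s_j$. The *depth* of a vector is the least weight occurring in it. A subspace $P$ has a multiset of depths, namely the degrees of its associated graded space. Put
$$\operatorname{wt}P=\sum s,\qquad \ell_t(P)=\sum(t-s)_+=\int_{-\infty}^t\dim(P/P_{\ge\sigma})\,d\sigma,$$
where both sums run over this multiset. We also use $\ell_t$ for subspaces of Laurent series whose depths are bounded below.

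**Lemma 4.2.** Let $M=\bigoplus Oe_j$. Let $W\subset K^n$ be a subspace and let $P\subset M$ be a finitely generated submodule. Write $\overline W$ and $\overline P$ for the images of $W\cap M$ and $P$ in $\Bbbk^n$. Adjoin $\tau$ and put $M_\tau=\bigoplus\tau^{-s_j}Oe_j$. For all sufficiently small $\eta$,
$$[W\cap M_\tau:W\cap M]=\eta\operatorname{wt}\overline W,\qquad[P:P\cap M_\tau]\ge\eta\,\ell_0(\overline P).$$

*Proof.* Let $(p_J)$ be a primitive Plücker vector of $W$. The first index equals $\min_J\big(v(p_J)+\eta\sum_{j\in J}s_j\big)$. For small $\eta$ the minimum is attained where $v(p_J)=0$, and it equals $\eta\operatorname{wt}\overline W$.

For the second statement, take a basis of $\overline P$ adapted to depth and lift its vectors of negative depth to $P$. Apply the first statement to their span. ∎

### 4.1. Reduction to a local algebra

We prove Theorem 4.1 by induction on $d$. The case $d=1$ is immediate. Let $d\ge2$, put $\mathfrak g=\mathfrak{gl}_d$, and let $(x,\Lambda)$ be extremal. We must show that $c\le C_d$.

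Here $Z$ is an associative algebra. Suppose that its image $\mathfrak h\subset\mathfrak g(\Bbbk)$ contains an idempotent other than $0$ and $1$. This idempotent lifts to an idempotent of $Z$, as a spectral projector of any lift. After conjugating and translating, we have $x=x_1\oplus x_2$. Then $\mu(x)\le\mu(x_1)+\mu(x_2)$ and $\deg x=\deg x_1+\deg x_2$, so induction applies.

We may therefore assume that $\mathfrak h=\Bbbk\cdot1\oplus J$ with $J$ a nilpotent ideal.

### 4.2. A Lagrangian subalgebra and its generic element

Let $\mathfrak d=\mathfrak g[\varepsilon]/(\varepsilon^2)$. On $\mathfrak d$ and on $\mathfrak g((\varepsilon))$ use the bilinear form given by the coefficient of $\varepsilon$ in $\operatorname{tr}(ab)$. The subalgebra
$$\mathcal L=(1+\varepsilon x)\,\mathfrak g(K)\,(1-\varepsilon x)=\{a+\varepsilon[x,a]:a\in\mathfrak g(K)\}\subset\mathfrak d(K)$$
is Lagrangian, and $\mathcal L\cap\mathfrak d(O)\cong Z$. Let $\overline{\mathcal L}\subset\mathfrak d(\Bbbk)$ be its reduction and let $\Gamma\subset\mathfrak g(\Bbbk)[[\varepsilon]]$ be the preimage of $\overline{\mathcal L}$. Then $\Gamma$ is its own annihilator. We have $\Gamma=\Bbbk\cdot1\oplus\Gamma_+$, where $\Gamma_+$ consists of the elements with nilpotent constant term.

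Let $V=\Bbbk^d$. Let $\overline E\subset V[\varepsilon]/(\varepsilon^2)$ be the reduction of the graph $(1+\varepsilon x)K^d$, and let $E\subset V[[\varepsilon]]$ be its preimage. Define $E'$ in the same way from the row vectors $\phi(1-\varepsilon x)$. Then $E$ is the annihilator of $E'$ for the pairing given by the coefficient of $\varepsilon$. Moreover
$$\Gamma E\subset E,\qquad u\phi\in\Gamma_+\quad\text{for all }u\in E,\ \phi\in E'.\tag{4.1}$$
Indeed $u\phi$ lies in $\Gamma$, and its constant term is a non-invertible element of $\mathfrak h$.

Choose a topological basis $\gamma_j$ of $\Gamma_+$ that ends with the standard basis of $\varepsilon^2\mathfrak g[[\varepsilon]]$. Adjoin Gauss variables $t_j$ to $K$, extend scalars throughout, and put
$$z=\sum_jt_j\gamma_j\in\Gamma_+.$$
Specializing $z$ to $\varepsilon^2$ times a diagonal matrix shows that its eigenvalues $z_1,\dots,z_d$ are distinct and nonzero. They are Puiseux series in $\varepsilon$. Put
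$$r_i=\operatorname{ord}z_i>0,\qquad\rho_{il}=\operatorname{ord}(z_i-z_l)>0\quad(i\ne l).$$

The derivations $\partial_j=\partial/\partial t_j$ act on Puiseux series coefficientwise and do not lower orders. We have $\partial_jz=\gamma_j$. So in an eigenbasis of $z$, the diagonal entries of $\gamma_j$ are the $\partial_jz_i$. By linearity we obtain:

$(\ast)$ *The $i$-th diagonal entry of every element of $\Gamma_+$ has order at least $r_i$.*

The centralizer $\mathfrak t=\Bbbk((\varepsilon))[z]$ is a product of fields $L_\beta=\Bbbk((\varepsilon^{1/e_\beta}))$, with $\sum e_\beta=d$. Accordingly $V((\varepsilon))=\bigoplus V_\beta$, where $V_\beta$ is a line over $L_\beta$. Write $r_\beta$ for the order of $z$ in $L_\beta$.

Define depth on $V_\beta$ to be order plus a constant. Choose the constant so that the projection of $E$ to $V_\beta$ has minimal depth $-(1-r_\beta)/2$. The depth of a sum over $\beta$ is the minimum of the depths of its components. This induces depths on row vectors and on $\mathfrak g((\varepsilon))$. Over the field of Puiseux series, an eigenbasis of $z$ is orthogonal for depth.

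By (4.1) and $(\ast)$, the $\beta$-components of elements of $E'$ have depth at least $(1+r_\beta)/2$. Taking annihilators, we get
$$\bigoplus_\beta(V_\beta)_{>(1-r_\beta)/2}\ \subset\ E\ \subset\ \bigoplus_\beta(V_\beta)_{\ge-(1-r_\beta)/2}.\tag{4.2}$$

### 4.3. The perturbation

Two norms on a finite-dimensional space over $\Bbbk((\varepsilon))$ have a common orthogonal basis. So there is $\hat g\in\mathrm{GL}_d(\Bbbk[[\varepsilon]])$ whose columns are orthogonal for depth. Let their depths be $\nu_1,\dots,\nu_d$.

Lift $\hat g$ modulo $\varepsilon^2$ to $g=(1+\varepsilon\xi)h$ with $h\in\mathrm{GL}_d(O)$ and $\xi\in A$. Put $x'=h^{-1}(x-\xi)h$. Replacing $x$ by $x'$ changes $\mathcal L$ and the graph of $x$ by the change of basis $g$. In the new basis, the matrix unit $\varepsilon^ne_{il}$ has depth $n+\nu_i-\nu_l$.

Now adjoin $\tau$ with $\eta$ small. Put $\tau^\nu=\operatorname{diag}(\tau^{\nu_i})$ and
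$$x_1=\tau\cdot\tau^{\nu}x'\tau^{-\nu}.$$
We shall show that passing from $x$ to $x_1$ lowers $\deg$ by at least $7d\eta/8$, and lowers $\mu$ by at most about $d^2\eta/8$.

**Lemma 4.3.** We have
$$\mu(x_1)\ge c\deg x+\eta\Big(\ell_1([z,\Gamma])+\ell_0\big((\operatorname{ad}z)^{-1}\operatorname{pr}\Gamma\big)-\ell_1(\Gamma)-\ell_0(\Gamma)\Big),$$
where $\operatorname{pr}$ is the orthogonal projection onto $\mathfrak t^\perp$ and $(\operatorname{ad}z)^{-1}$ is taken on $\mathfrak t^\perp$.

*Proof.* Work in the new basis. Let $M=\mathfrak d(O)$, and define $M_\tau$ from the depths as in Lemma 4.2. Define $\pi:\mathfrak d(K)\to\mathfrak g(K)$ by $\pi(a+\varepsilon b)=b-[x',a]$. Its kernel is $\mathcal L$, and $\pi M=Z^\vee$. Write $\Lambda$ also for $h^{-1}\Lambda h$.

Let $\partial$ run over the derivations defining $\Lambda$ and over finitely many $\partial_j$. All of them kill $\tau$. Put
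$$\Lambda_1=\pi M_\tau+\sum_\partial O\,\partial x'.$$
The map $b\mapsto\tau\cdot\tau^\nu b\tau^{-\nu}$ sends $\pi M_\tau$ to $A+[x_1,A]$ and sends $\partial x'$ to $\partial x_1$. Hence $\mu(x_1)\ge[\Lambda_1:\pi M_\tau]$.

Direct differentiation gives
$$\partial x'=h^{-1}(\partial x)h-\pi(g^{-1}\partial g),\qquad g^{-1}\partial g\in M.$$
So $\Lambda_1+\pi M=\Lambda+\pi M_\tau$. Since $\partial_jx=0$, the lattice $\Lambda_1$ contains $\pi\Theta$, where $\Theta=\sum_jO\,g^{-1}\partial_jg$. We take enough indices $j$ for $\overline\Theta$ to contain the reductions of all the $g^{-1}\partial_jg$. Lemma 4.2 gives
$$[\Lambda+\pi M_\tau:\Lambda_1]\le[M:(M\cap M_\tau)+\Theta]\le\eta\big(\ell_0(\mathfrak d)-\ell_0(\overline\Theta)\big).$$

The bilinear form identifies $\mathcal L$ with the dual of $\mathfrak d/\mathcal L\cong\mathfrak g$, and it pairs depth $s$ with depth $1-s$. Under this identification:

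- the dual of $\pi M$ is $\mathcal L\cap M$;
- the dual of $\pi M_\tau$ is $\mathcal L\cap M_\tau^\vee$, where $M_\tau^\vee$ is the lattice of Lemma 4.2 for the weights $s-1$;
- the dual of $\Lambda$ is a submodule of $\mathcal L\cap M$ whose reduction contains $[\overline{\mathcal L},\overline{\mathcal L}]$, by Lemma 2.1.

Thus Lemma 4.2 gives
$$[\Lambda+\pi M_\tau:\Lambda]\ge\eta\,\ell_1([\overline{\mathcal L},\overline{\mathcal L}]),\qquad[\pi M_\tau:\pi M]=\eta(N-\operatorname{wt}\overline{\mathcal L}).$$
Since $\overline{\mathcal L}$ is Lagrangian, the multiplicity of $s$ in $\overline{\mathcal L}$ equals the multiplicity of $1-s$ in $\mathfrak d/\overline{\mathcal L}$. Therefore
$$N-\operatorname{wt}\overline{\mathcal L}=\ell_1(\overline{\mathcal L})+\ell_0(\overline{\mathcal L})-\ell_0(\mathfrak d).$$
Combining these relations with $[\Lambda:\pi M]=c\deg x$ yields
$$\mu(x_1)\ge c\deg x+\eta\big(\ell_1([\overline{\mathcal L},\overline{\mathcal L}])+\ell_0(\overline\Theta)-\ell_1(\overline{\mathcal L})-\ell_0(\overline{\mathcal L})\big).$$

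We may replace the four spaces by their preimages in $\mathfrak g[[\varepsilon]]$, because the contributions of $\varepsilon^2\mathfrak g[[\varepsilon]]$ cancel. In the original basis, the first preimage contains $[z,\Gamma]$ and the second contains every $\partial_j\hat g\cdot\hat g^{-1}$.

Over the Puiseux field, write $\hat g\,\varepsilon^{-\nu}=PQ$. Here the columns of $P$ are eigenvectors of $z$ of depth $0$, and $Q$ is integral with integral inverse. Then
$$\partial_j\hat g\cdot\hat g^{-1}\equiv\partial_jP\cdot P^{-1}\pmod{\text{depth}\ge0}.$$
Differentiating $z=P\operatorname{diag}(z_i)P^{-1}$ gives $\gamma_j\equiv[\partial_jP\cdot P^{-1},z]\pmod{\mathfrak t}$. Hence
$$\operatorname{pr}(\partial_j\hat g\cdot\hat g^{-1})\equiv-(\operatorname{ad}z)^{-1}\operatorname{pr}\gamma_j\pmod{\text{depth}\ge0}.$$
The projection $\operatorname{pr}$ does not lower depth, and $\operatorname{pr}1=0$. So $\ell_0$ of the second preimage is at least $\ell_0((\operatorname{ad}z)^{-1}\operatorname{pr}\Gamma)$. ∎

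### 4.4. The loss of moduli

**Lemma 4.4.** We have $\mu(x_1)\ge c\deg x-\eta\cdot\frac{7d}{8}C_d$.

*Proof.* Decompose $\mathfrak g((\varepsilon))=\mathfrak t\oplus\bigoplus_\rho\mathfrak g^\rho$, where $\mathfrak g^\rho$ is the sum of the root spaces of $z$ with $\rho_{il}=\rho$. This decomposition is defined over $\Bbbk((\varepsilon))$. It is orthogonal both for the bilinear form and for depth. On $\mathfrak g^\rho$, the map $\operatorname{ad}z$ raises depth by exactly $\rho$.

Choose a topological $\Bbbk$-basis $\mathcal B$ of $\mathfrak g((\varepsilon))$ that is compatible with the decomposition and whose leading terms form a basis of the graded space. Write $s_b$ for the depth of $b$. We can arrange that the dual basis of the graded space is given by an involution $b\mapsto b^*$ of $\mathcal B$, with $s_{b^*}=1-s_b$. In $L_\beta$ we use scalar multiples of the powers of $\varepsilon^{1/e_\beta}$.

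Call $B\subset\mathcal B$ *admissible* if $\operatorname{gr}\Gamma$ projects bijectively onto the span of $B$. Admissible sets exist. Since $\operatorname{gr}\Gamma$ is Lagrangian, if $B$ is admissible then so is $B'=\{b^*:b\notin B\}$.

If $B$ is admissible, then $\Gamma$ surjects onto the span of each finite subset of $B$. So the integral formula for $\ell_t$ gives
$$\ell_1([z,\Gamma])\ge\sum(1-s_b-\rho_b)_+,\qquad\ell_0((\operatorname{ad}z)^{-1}\operatorname{pr}\Gamma)\ge\sum(\rho_b-s_b)_+.$$
Both sums run over $b\in B\setminus\mathfrak t$, and $\rho_b$ is defined by $b\in\mathfrak g^{\rho_b}$. Thus the bracket in Lemma 4.3 is at least $-\sum_{b\in B}\varphi_b$, where
$$\varphi_b=\begin{cases}(1-s_b)_++(-s_b)_+-(1-s_b-\rho_b)_+-(\rho_b-s_b)_+,&b\notin\mathfrak t,\\(1-s_b)_++(-s_b)_+,&b\in\mathfrak t.\end{cases}$$
We average this bound over $B$ and $B'$.

*Root spaces.* If $\rho\ge1$, then $\varphi_b\le0$ by convexity. If $\rho<1$, then
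$$\varphi_b=(\mathbf 1_{[0,\rho)}*\mathbf 1_{[0,1-\rho)})(s_b),$$
which is symmetric under $s_b\mapsto1-s_b$. So the average over $B$ and $B'$ is half the sum over $\mathcal B$.

The multiset of depths of $\mathfrak g^\rho$ is invariant under translation by $1$ and by $\rho$. Every half-open interval of length $\rho$ therefore contains $\rho\dim\mathfrak g^\rho$ of them. Hence $\mathfrak g^\rho$ contributes $\frac12\rho(1-\rho)\dim\mathfrak g^\rho$. All root spaces together contribute at most
$$\frac12\sum_{i\ne l}\rho_{il}(1-\rho_{il})_+\le\frac{d^2-d}8.\tag{4.3}$$

*The torus.* By $(\ast)$, an admissible set contains no element of $L_\beta$ of depth less than $r_\beta$, with at most one exception in all. That exception has depth $0$ and contributes $1$.

For $b\in L_\beta$ with $0<s_b<1$, exactly one of $b\in B$ and $b^*\in B'$ holds. So $L_\beta$ contributes at most
$$T_\beta=\frac12\sum_{j=1}^{e_\beta-1}f(j/e_\beta),\qquad f(s)=\begin{cases}\max(s,1-s),&\min(s,1-s)\ge r_\beta,\\\min(s,1-s),&\text{otherwise.}\end{cases}$$
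Since $T_\beta\le3(e_\beta-1)/8$, the total is at most $(d^2+2d+5)/8$. For $d\ge6$ this is at most $\frac{7d}8C_d$.

*The case $d\le5$.* Let $\widetilde T_\beta$ be $T_\beta$ minus the saving in (4.3) that comes from pairs of eigenvalues within $L_\beta$. For such pairs $\rho_{il}\in\frac1{e_\beta}\mathbb Z$, and $\rho_{il}=1/e_\beta$ if $r_\beta=1/e_\beta$. This gives the following bounds.

| case | bound for $T_\beta$ | saving at least | bound for $\widetilde T_\beta$ |
|---|---|---|---|
| $e=1$ | $0$ | $0$ | $0$ |
| $e=2$ | $1/4$ | $0$ | $1/4$ |
| $e=3$ | $2/3$ | $1/12$ | $7/12$ |
| $e=4$, $r=1/4$ | $1$ | $3/8$ | $5/8$ |
| $e=4$, $r\ge1/2$ | $1/2$ | $0$ | $1/2$ |
| $e=5$, $r=1/5$ | $7/5$ | $9/10$ | $1/2$ |
| $e=5$, $r\ge2/5$ | $4/5$ | $0$ | $4/5$ |

For $d=2,3,4,5$, the sum $\sum\widetilde T_\beta$ is thus at most $\frac14,\frac7{12},\frac58,\frac56$ respectively. In each case
$$1+\frac{d^2-d}8+\sum_\beta\widetilde T_\beta\le\frac{7d}8.\qquad∎$$

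### 4.5. The drop in degree

**Lemma 4.5.** We have $\deg x_1\le\deg x-\eta\cdot\frac{7d}8$.

*Proof.* Apply Lemma 4.2 to the graph of $x'$. It gives
$$\frac{\deg x-\deg x_1}{\eta}=\operatorname{wt}\overline E-\sum\nu_i=d+\operatorname{wt}\overline E-\operatorname{wt}(\varepsilon V).\tag{4.4}$$

The space $V_\beta$ has a topological $\Bbbk$-basis, orthogonal for depth, that is a union of $r_\beta e_\beta$ *chains* $\{z^nu:n\in\mathbb Z\}$. Along each such chain the depth increases in steps of $r=r_\beta$. Summing over all chains of all the $V_\beta$, we have $\sum1/r=d$.

Fix a total order $<$ on this basis that refines depth. Let $S$ be the set of least basis vectors occurring in nonzero elements of $E$. Define $S_0$ in the same way for $\varepsilon V[[\varepsilon]]$. Put
$$\mathcal E(S)=\sum_{b\in S,\ s_b<0}|s_b|+\sum_{b\notin S,\ s_b>0}s_b.$$
The right side of (4.4) equals $d+\mathcal E(S_0)-\mathcal E(S)$, and $\mathcal E(S_0)\geq 0$. So it suffices to prove $\mathcal E(S)\le d/8$.

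Identify an edge $(b,zb)$ of a chain with the interval $[s_b,s_b+r]$. Call it an *ascent* if $b\notin S$ and $zb\in S$. Call it a *descent* if $b\in S$ and $zb\notin S$. Each chain has one more ascent than it has descents. By (4.2), every ascent has its midpoint in $[-\frac12,\frac12]$, and every descent is contained in $[-\frac12,\frac12]$.

For an interval $I$ with midpoint $m$ and length $r$ put
$$Q(I)=\frac{m^2}{2r},\qquad f(I)=\frac1{8r}-Q(I).$$
The values of $Q$ on the two edges at $b$ differ by $s_b$. Summation by parts shows that a chain contributes
$$\sum_{\rm ascents}Q-\sum_{\rm descents}Q-Q(I_0)$$
to $\mathcal E(S)$, where $I_0$ is the edge with $s_b\le0<s_b+r$. Therefore
$$\mathcal E(S)\le\frac d8-\sum_{\rm ascents}f+\sum_{\rm descents}f.\tag{4.5}$$

We have $f\ge0$ on ascents. Also $f(I')\ge f(I)$ whenever $I'\subset I\subset[-\frac12,\frac12]$. To see this, let $y$ be the largest absolute value of a point of $I$, and let $r'\le r$ be the length of $I'$. Then
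$$2f(I')\ge\frac{1/4-y^2}{r'}+y-\frac{r'}4\ge\frac{1/4-y^2}{r}+y-\frac r4=2f(I).$$
So it suffices to assign to each descent, injectively, an ascent contained in it.

Define a second order by $b\prec b'$ if and only if $zb<zb'$. Let $S'$ be the set of $\prec$-least basis vectors occurring in nonzero elements of $E$. Since $zE\subset E$, we have $zS'\subset S$.

By (4.2), the sets $S$ and $S'$ agree outside the finite set of basis vectors with $|s_b|\le(1-r)/2$. On that finite set, pass from $<$ to $\prec$ by adjacent transpositions, reversing each pair at most once. Transposing adjacent vectors $b<b'$ either leaves the set of least vectors unchanged or replaces $b$ by $b'$. Following these replacements gives a bijection $b\mapsto b'$ from $S\setminus S'$ to $S'\setminus S$ such that $b<b'$ and $zb'<zb$.

If $(b,zb)$ is a descent, then $b\in S\setminus S'$. Its partner satisfies $b'\notin S$ and $zb'\in S$. So $(b',zb')$ is an ascent, and it is contained in $(b,zb)$. By (4.5), $\mathcal E(S)\le d/8$. ∎

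*End of the proof of Theorem 4.1.* Proposition 2.2(1) and Lemmas 4.4 and 4.5 give
$$c\deg x-\eta\tfrac{7d}8C_d\le\mu(x_1)\le c\deg x_1\le c\deg x-\eta\tfrac{7d}8c.$$
Hence $c\le C_d$. ∎

## 5. Proof of Theorem B

**Upper bounds.** Let $x\in\mathfrak{sl}_d(K)$. Choose a basis $e_1,\dots,e_d$ of $O^d$ in which $x$ is upper triangular, with eigenvalues $\lambda_i$. Filter $\mathfrak{gl}_d$ by the subspaces of matrices that kill $e_1,\dots,e_i$. Then $\operatorname{ad}x$ is block triangular with diagonal blocks $x-\lambda_i$. A product of minors of the diagonal blocks is a minor, so
$$w(x)\ge\sum_i\deg(x-\lambda_i).$$
Choose an eigenvalue $\lambda$ with $\deg(x-\lambda)\le w(x)/d$. The projection $\mathfrak{gl}_d\to\mathfrak{sl}_d$ maps tangent lattices at $x-\lambda$ onto tangent lattices at $x$. By Theorem 4.1,
$$\mu_{\mathfrak{sl}_d}(x)\le\mu_{\mathfrak{gl}_d}(x-\lambda)\le\frac{C_d}d\,w(x).$$
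Thus $c(\mathfrak g)\le C_d/d$ for every form $\mathfrak g$ of $\mathfrak{sl}_d$, and $\alpha(U)\le2C_d/d$. This proves (2). Together with the bound $\alpha(U)\ge2/d$ of [LL], it also proves (1).

**Lower bound.** We refine the idea of [LL, §§8, 11] of counting vertices of the building. Let $\varpi$ be a uniformizer of $F$. Put $L=O_F^d$, $m=\lfloor d/2\rfloor$ and $N=d^2-1$, and identify $\mathfrak{sl}_d(F)$ with $\mathfrak{gl}_d(F)/F$.

For $n\ge1$ there are at least $q^{nm(d-m)}$ lattices $L'\supset L$ with $L'/L\cong(O_F/\varpi^n)^m$. No two of them are homothetic. For each such $L'$, consider the elements $x=\varpi^{-2n}y$, where $y\in\operatorname{End}(L')$ has irreducible characteristic polynomial modulo $\varpi$. Their classes modulo scalars form a set of measure $\gg q^{2nN}$. These sets are disjoint for different $L'$, because the lattices stable under such a $y$ are all homothetic.

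Let $\mathfrak a$ and $\mathfrak a'$ be the traceless parts of $\operatorname{End}(L)$ and $\operatorname{End}(L')$. They have the same volume, and
$$\varpi^n\mathfrak a'\subset\mathfrak a\subset\varpi^{-n}\mathfrak a',$$
where each inclusion has index $q^{nN}$. Since $[x,\varpi^n\mathfrak a']\subset\varpi^{-n}\mathfrak a'$, we get $w(x)\le2nN$.

So the integral (2.1) is $\gg q^{n(m(d-m)-Ns)}$ for every $n$. It therefore diverges for $0<s<m(d-m)/N$. This proves (3). ∎

## 6. Proof of Theorem C

The lower bound follows from Theorem B(3). For the upper bound we use the Euler product
$$\zeta_{\mathrm{SL}_d(\mathbb Z)}=\zeta_{\mathrm{SL}_d(\mathbb C)}\prod_p\zeta_{\mathrm{SL}_d(\mathbb Z_p)},$$
whose first factor has abscissa $2/d$ [LL].

Put $c=C_d/d$ and fix $s>2c+7/d=2/7+8/d$. Every factor converges at $s$, so we may assume that $p$ is large in terms of $d$. Implied constants depend only on $d$ and $s$.

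We use three facts about finite groups.

- For fixed $n$ and $t>2/n$, the sum $\zeta_{\mathrm{SL}_n(\mathbb F_p)}(t)$ is bounded in $p$ [LS].
- Nontrivial characters of $\mathrm{SL}_d(\mathbb F_p)$ have degree $\gg p^{d-1}$ [LaS].
- The number of irreducible characters above an invariant character of a normal subgroup is at most the class number of the quotient [Ga].

The first two give $\zeta_{\mathrm{SL}_d(\mathbb F_p)}(s)-1\ll p^{-4(d-1)/d}$, which is summable over $p$. It remains to treat the characters of $\mathrm{SL}_d(\mathbb Z_p)$ that do not factor through $\mathrm{SL}_d(\mathbb F_p)$.

Put $A=\mathrm{Mat}_d(\mathbb Z_p)$. Each such character lies under an irreducible character $\chi$ of $A^\times$ that is trivial on the scalars $1+p\mathbb Z_p$ and has degree at most $d$ times larger. Each such $\chi$ has at most $d$ constituents on $\mathrm{SL}_d(\mathbb Z_p)$.

**Step 1: attaching a matrix to $\chi$.** Let $R$ be a ring with $pA\subset R\subset A$, and let $\mathfrak n$ be its Jacobson radical. For large $p$, the group $1+\mathfrak n=\exp\mathfrak n$ is torsion-free of dimension less than $p$, so the orbit method applies to it [GS]. Its irreducible characters $\theta$ correspond to orbits of classes $x+\mathfrak n^\vee$ in $\mathrm{Mat}_d(\mathbb Q_p)/\mathfrak n^\vee$, with duals taken for the trace form. Put
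$$R_x=\{z\in R:[x,z]\in\mathfrak n^\vee\},$$
which is a ring. Then $\theta(1)^2=|\mathfrak n/(\mathfrak n\cap R_x)|$, and the stabilizer of $\theta$ in $R^\times$ is $(\mathfrak n+R_x)^\times$.

Start with $R=A$ and a constituent $\theta$ of $\chi$ on $1+pA$. By Clifford theory, $\chi$ is induced from a character of $(\mathfrak n+R_x)^\times$ above $\theta$. Replace $R$ by $\mathfrak n+R_x$, whose radical contains $\mathfrak n$. Choose a constituent on the new radical subgroup, and represent it by changing $x$ within its old class. Then repeat.

The process stops when $R=\mathfrak n+R_x$. At that point $\chi=\operatorname{Ind}_{R^\times}^{A^\times}\chi'$, where $\chi'$ lies above an invariant character $\theta$. The class $x+A$ determines the whole sequence of rings, and also $\theta$.

The map $z\mapsto[x,z]$ induces a derivation
$$R/\mathfrak n=R_x/(\mathfrak n\cap R_x)\longrightarrow\mathfrak n^\vee/R^\vee.$$
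It is well defined because $\operatorname{tr}([x,z]z')=-\operatorname{tr}([x,z']z)$ and $R=\mathfrak n+R_x$. It is inner because $R/\mathfrak n$ is separable. After changing $x$ by an element of $\mathfrak n^\vee$, we therefore have $[x,R_x]\subset R^\vee$. Put $D_x=|A/R|\,\theta(1)$. Then
$$p^{w(x)}\le|A/R_x|\cdot|R^\vee/A|=D_x^2,\qquad\chi(1)\gg D_x\,\frac{\chi'(1)}{\theta(1)}.$$
The condition on the central character lets us subtract a scalar in $p^{-1}\mathbb Z_p\subset\mathfrak n^\vee$ so that $\operatorname{tr}x=0$. Also $x\notin A$, since $\chi$ is nontrivial on $1+pA$.

**Step 2: summing over $\chi'$.** We claim that
$$\sum_{\chi'}\big(\chi'(1)/\theta(1)\big)^{-s}\ll p\,|A/R|^{4/d}.\tag{6.1}$$
Write $R/\mathfrak n=\prod\mathrm{Mat}_{n_j}(\mathbb F_{p^{f_j}})$. Then $\sum n_jf_j\le d$. Recall that $\mathrm{GL}_n(\mathbb F_q)$ has at most $q^n$ conjugacy classes.

Suppose first that all $n_j\le d/2$. Over $\overline{\mathbb F}_p$, the algebra $R/pA$ preserves a flag with steps of size at most $d/2$, so $|A/R|\ge p^{d^2/4}$. There are at most $p^d$ characters $\chi'$, and (6.1) follows.

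Otherwise some $n_j=n>d/2$, and $|A/R|\ge p^{n(d-n)}\ge p^{d(d-n)/2}$. The group $\mathrm{SL}_n(\mathbb F_p)$ is perfect and has trivial Schur multiplier. So $\theta$ has a unique extension $\tilde\theta$ to its preimage, and the characters of that preimage above $\theta$ are the $\tilde\theta\psi$ with $\psi\in\operatorname{Irr}\mathrm{SL}_n(\mathbb F_p)$. Each is fixed by the other factors of $(R/\mathfrak n)^\times$, so at most $p^{1+d-n}$ characters $\chi'$ lie above it. The sum is therefore at most $p^{1+d-n}\zeta_{\mathrm{SL}_n(\mathbb F_p)}(s)$. Since $s>4/d>2/n$, this proves (6.1).

**Step 3: summing over $x$.** Write $s-4/d=2c+2\delta$, so that $\delta>3/(2d)$. By Steps 1 and 2, the characters attached to the orbit of $x+A$ contribute
$$\ll p\,D_x^{4/d-s}\le p^{1-(c+\delta)w(x)}.$$
That orbit has $\gg p^{w(x)}$ elements. So the total contribution is
$$\ll p\int_{\mathfrak{sl}_d(\mathbb Q_p)\setminus A}p^{-(1+c+\delta)w(x)}\,dx.$$

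Take the compactification $X$ of Proposition 2.2 over $\mathbb Q$. For large $p$ it has good reduction. Then $w=\sum w_in_i$, and the set of $x$ with given values $n_i(x)=n_i$ has measure $\ll p^{\sum a_in_i}$. By Section 5, $a_i\le(1+c)w_i$. Moreover $w_i\ge2d-2$, because $\operatorname{ad}Y$ has rank at least $2d-2$ for every nonzero $Y\in\mathfrak{sl}_d$. The total is therefore
$$\ll p\sum_{(n_i)\ne0}p^{-\delta\sum w_in_i}\ll p^{1-\delta(2d-2)}\le p^{-3/2}.$$
This is summable over $p$, so the Euler product converges at $s$. ∎
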